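\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\SK}{\textsf{SK}}
\newcommand{\SDR}{\textsf{SDR}}
\newcommand{\tX}{\widetilde X}
\newcommand{\bF}{\bar F}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\prt}{\mathrm{part}}
\newcommand{\topic}[1]{\medskip\noindent\underline{\bf #1}\ }

\title{A PTAS for Stochastic Knapsack without Extra Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
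\maketitle

\begin{abstract}
We study the adaptive stochastic knapsack problem, in which the size of an item is revealed only when the item is inserted. Nearly optimal policies were known to be computable when the algorithm is given a slightly larger knapsack. For the true capacity, the best polynomial time guarantee was $2+\e$. We obtain the following results.
\begin{enumerate}
\item For every $\e>0$, a randomized polynomial time algorithm finds a policy that earns a $1-\e$ fraction of the adaptive optimum and uses no extra capacity. The distributions are arbitrary, sizes are written in binary, and the profit of an item may be correlated with its size.
\item The same holds for scheduling stochastic jobs on one machine when the reward of each job is an arbitrary nonincreasing function of its starting time.
\end{enumerate}
Both results follow from a boosting theorem: any approximation algorithm for the scheduling problem can be used as a black box to build a strictly better one.
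\end{abstract}

\section{Introduction}

We study the stochastic knapsack problem of Dean, Goemans and Vondr\'ak~\cite{DGV} and a scheduling problem that contains it. The known approximation schemes~\cite{BGK,LY} round all sizes to a grid with constantly many points and pay for the rounding with extra capacity. With the true capacity, an arbitrarily small change in a size can destroy a constant fraction of the profit, and unboundedly many scales can matter at once. We show that an approximation scheme nevertheless exists.

\topic{Terminology:}
All distributions have finite support and are listed explicitly, with numbers in binary. A \emph{policy} may be randomized, and its \emph{value} is its expected reward. $\opt$ is the largest value of any adaptive policy. An \emph{$\alpha$-algorithm} runs in randomized polynomial time and returns a policy that can be executed in polynomial time. With high probability, this policy has value at least $\alpha\opt$.

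\subsection{Stochastic Knapsack}

In the stochastic knapsack problem (\SK) there are $n$ items and a capacity $C$. Item $j$ has a random size $X_j\ge0$ and a random profit $P_j\ge0$. These two may be correlated, but different items are independent. A policy inserts items one by one and sees each outcome before choosing the next item. The first item that does not fit earns nothing and ends the process.

For fixed profits, the approximation factor was improved from $3+\e$~\cite{DGV} to $8/3+\e$~\cite{BGK} and then to $2+\e$~\cite{Bha}. For correlated profits, Gupta, Krishnaswamy, Molinaro and Ravi~\cite{GKMR} gave the first constant, and Ma~\cite{Ma} obtained $2+\e$. With capacity $(1+\e)C$, a factor $1+\e$ was achieved by Bhalgat, Goel and Khanna~\cite{BGK}, and by Li and Yuan~\cite{LY} with correlations and cancelations. Fu, Li and Xu~\cite{FLX} list improving the ratio for the true capacity as an open problem, and $2+\e$ is still the bound reported in~\cite{BT}.

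\topic{Our Results:}

\begin{thm}\label{thm:sk}
For every fixed $\e>0$ there is a $(1-\e)$-algorithm for \SK\ with correlated profits. Its policy uses the original capacity $C$.
\end{thm}

The degree of the polynomial grows extremely fast with $1/\e$. The theorem is about approximability, and we make no claim of practicality.

\subsection{Scheduling with Decaying Rewards}

In \emph{scheduling with decaying rewards} (\SDR), the items have independent nonnegative integer sizes $X_j$. Item $j$ also has a nonincreasing step function $r_j\ge0$ on the nonnegative integers, which vanishes after time $C$. A policy starts at time $0$. At time $t$ it may stop, idle, or \emph{play} an unused item $j$. A play earns $r_j(t)$ and advances the time to $t+X_j$.

After scaling the sizes to integers, \SK\ is the case $r_j(t)=\E[P_j\cdot\mathbf 1(t+X_j\le C)]$. The same formula covers a separate deadline for each item.

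\topic{Our Results:}

\begin{thm}\label{thm:sdr}
For every fixed $\e>0$ there is a $(1-\e)$-algorithm for \SDR.
\end{thm}

\begin{thm}\label{thm:boost}
For every $\e>0$ there is a $\delta>0$ such that for all $\alpha\in[1/8,1-\e]$, an $\alpha$-algorithm for \SDR\ yields an $(\alpha+\delta)$-algorithm for \SDR.
\end{thm}

\topic{Our techniques:}
We hand pieces of the instance to the given $\alpha$-algorithm, and beat $\alpha$ in one of two ways.

The first applies to \emph{late} plays, whose size is small compared with the elapsed time, relative to their reward. A policy can pay for rounding these sizes with time that it saves by omitting other plays. Section~\ref{sec:late} builds a dynamic program that schedules such plays itself and delegates the others to the $\alpha$-algorithm. Each item may be used only once, but the program has only constant memory. It tracks a set of items of bounded weight, found by iteration, and records only how many of each type remain. An online substitution lemma shows that this suffices, even though items of one type have slightly different deadlines.

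The second applies when items occasionally run so long that the policy misses valuable opportunities. With suitable prices, the $\alpha$-algorithm earns an $\alpha$ fraction of the reward while causing only an $\alpha$ fraction of these long runs. We therefore reach later opportunities more often than the optimum does. Section~\ref{sec:cut} cuts the time axis so that one of the two gains exceeds the cost of cutting. The cuts depend on the marginals of an optimal policy, which we replace by a round-or-cut iteration.

\subsection{Other Related Work}

Several variants of \SK\ are PSPACE-hard to solve exactly~\cite{DGV}. De~\cite{De} avoids extra capacity in the non-adaptive, chance-constrained problem for several families of distributions. With deterministic sizes, \SDR\ is the sequencing form of generalized incremental knapsack. For that problem, Faenza, Segev and Zhang~\cite{FSZ} gave a $(1/2-\e)$-approximation and a quasi-polynomial scheme.

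\topic{Prior Techniques:}
The scheme of~\cite{FSZ} also improves a black-box approximation repeatedly, by a different step that takes quasi-polynomial time. We take the mean-preserving rounding of small sizes and the use of blocks from~\cite{BGK,LY}, and the constraints on truncated means from~\cite{DGV,GKMR}. We also use linear grouping~\cite{FL}, shifting~\cite{HM}, round-or-cut~\cite{CFLP}, convex combinations built from an approximation algorithm~\cite{CV}, and attenuation by sampling as in~\cite{Ma}.

\section{Preliminaries}

To \emph{simulate} item $j$ is to draw an independent copy of $X_j$, idle for that long, and continue as if $j$ had been played. Idling is never needed: a policy can keep a nominal clock and play each item as early as possible. A \emph{scale} is a number in $\{0,1,2,4,8,\dots\}$. Put
\[
m_j(g)=\E[\min(X_j/g,1)]\quad(g>0),\qquad m_j(0)=m_j(1)=\Pr[X_j>0].
\]
For $0<g\le g'$ we have $m_j(g')\le m_j(g)\le (g'/g)\,m_j(g')$.

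\topic{Precision:}
Since $r_j(0)\le\opt$, sampling estimates the value of a policy to within $\opt$ divided by any polynomial, with exponentially small failure probability. Probabilities of events are estimated in the same way. In particular, we can amplify an $\alpha$-algorithm by repetition. We make polynomially many estimates, and their errors enter our bounds with polynomial coefficients. We therefore assume that all calls succeed, and suppress inverse polynomial errors.

\topic{Marginals:}
Let $\cT$ contain the scales up to the first one above $C$, and all times at which some $r_j$ changes. Let $t^+$ be the successor of $t$ in $\cT$. The \emph{marginal} $x(j,t)$ of a policy is the probability that it plays $j$ at a time in $[t,t^+)$. The value of the policy is $r\cdot x=\sum r_j(t)x(j,t)$. The next two lemmas are standard, and are proved in the appendix.

\begin{lem}\label{lem:base}
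The marginals of every policy satisfy, for all items $i$ and all positive $T\in\cT$,
\begin{equation}\label{eq:P}
\sum_t x(i,t)\le1,\qquad \sum_{j,\,t<T}x(j,t)\,m_j(T)\le2,\qquad \sum_{j,\,t<T}x(j,t)\Pr[X_j\ge T]\le1 .
\end{equation}
Moreover, \SDR\ has a $1/8$-algorithm.
\end{lem}

\begin{lem}\label{lem:mix}
Let $z_0,\dots,z_d$ be expectations of polynomially bounded statistics of a policy, and let $U_1,\dots,U_d$ be polynomially bounded. Suppose that for each $\lambda\in\prod_i[0,U_i]$ we can find a policy with $z_0+\sum_i\lambda_iz_i\ge v$. Then polynomially many calls give a mixture of these policies with $z_0+\sum_iU_i\min(z_i,0)\ge v$, up to an inverse polynomial error. The number $v$ need not be known.
\end{lem}

Taking $U_i$ to be a large polynomial enforces the constraint $z_i\ge0$.

\section{Gaining on Late Plays}\label{sec:late}

Assume that we have an $\alpha$-algorithm with $\alpha<1$, and put $c=(1-\alpha)^2/4$. Fix a constant $\Lambda_0\ge1$. Given a set $\cT_0$ of times, call a play of $j$ at time $t$ \emph{late} if
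\[
m_j(T)\le\Lambda_0\,r_j(t)\quad\text{for some }T\in\cT_0\text{ with }T\le t .
\]
Let $R(\pi)$ be the value of a policy $\pi$, and $R^{\rm late}(\pi)$ the part earned by late plays.

\begin{thm}\label{thm:late}
Fix $\xi>0$ and $\Lambda_0$. Given an instance with $\opt\le1$ and a set $\cT_0$ of at most $\Lambda_0$ times, we can find in polynomial time a policy whose value is at least $\alpha R(\pi)+cR^{\rm late}(\pi)-\xi$ for every policy $\pi$.
\end{thm}

We take $1/\xi$ to be a large integer and prove the bound with error $O(\xi)$. In this section $O(\cdot)$ hides absolute constants. Put $K=\xi^{-1/\xi}$ and $B=K(1+1/\xi)$. The following normalization is proved in the appendix.

\begin{lem}\label{lem:weights}
It suffices to prove Theorem~\ref{thm:late} in the following setting. We have $\opt\le2$. Each item has a \emph{weight} $w_j\in(0,1]$ with $r_j(t)\in\{0\}\cup[w_j/K,w_j]$ for all $t$. The policy $\pi$ makes only plays of positive reward, and their total weight is always at most $B$.
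\end{lem}

\subsection{A Substitution Lemma}

Our dynamic program will treat every item of a type as the best item of that type. The next lemma lets us deliver on this optimism.

\begin{lem}\label{lem:sub}
Fix $Q$ and $\delta>0$, and let $\beta>0$ be small enough. Let $U$ be a finite multiset in $[0,1]^Q$. Suppose that its points have equal measure at most $\beta$ and total measure at most $2$. Suppose also that every axis-parallel slab of width $h\ge\beta$ has measure at most $4h$.

Distinct members $u$ of $U$ are requested online. Each request comes with a threshold vector $z$, and $z$ is coordinatewise nonincreasing over time. Then, except for requests of total measure at most $\delta$, we can answer the requests by distinct members $v$ of $U$ so that
\[
u_i\le z_i\ \Longrightarrow\ v_i\le z_i-\beta\qquad\text{for all }i .
\]
\end{lem}

\begin{proof}
Put $\delta'=\delta/(4Q^2)$. An \emph{$h$-chain} for coordinates $\{i,i'\}$ is a subset of $U$ with no two points $u,v$ such that $u_i>v_i+h$ and $v_{i'}>u_{i'}+h$. Let $\Phi_{ii'}(h)$ be the maximum, over families of disjoint $h$-chains, of their total measure minus $\delta'$ times their number. This is nondecreasing in $h$ and lies in $[0,2]$.

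Take a rapidly decreasing sequence of $\lceil Q^2/\delta'\rceil+1$ numbers in $(0,1)$, and let $\beta$ be below all of them. Some consecutive terms $H>h$ satisfy $\Phi_{ii'}(H)\le\Phi_{ii'}(h)+\delta'$ for all pairs. Fix an optimal family of $h$-chains for each pair. It has at most $2/\delta'$ members, and every $H$-chain disjoint from it has measure at most $2\delta'$.

Divide space into cubes of side $H/8$. A \emph{group} consists of the points that share a cube and, for each pair of coordinates, lie in the same chain or in none. The number of groups is bounded in terms of $H,Q,\delta$. We answer each request inside its group.

Call $i$ \emph{hot} for a group while $z_i$ is within $H/4$ of the $i$th coordinate of the center of its cube. The set of hot coordinates changes at most $2Q$ times. For a coordinate that is not hot, any answer in the group satisfies the requirement.

Abandon a group if two coordinates for which it lies in no chain are hot together. At that moment its points are within $H/2$ of both thresholds. As $z$ is monotone, the points abandoned because of one pair form an $H$-chain. So the abandoned measure is at most $\delta/2$.

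In each remaining group we keep a partial injection $\varphi$ from unrequested points to unused answers. It satisfies $\|\varphi(u)-u\|_\infty\le d$, and $\varphi(u)_i\le u_i-\beta$ for hot $i$. A request $u$ is answered by $\varphi(u)$ if this is defined. Initially $\varphi$ is the identity and $d=h$.

Whenever the hot set changes to a nonempty set, we rebuild $\varphi$. Put $d'=d^{1/(2Q)}$ and split the domain of $\varphi$ into cubes of side $d'/2$. Sort each cube by one hot coordinate $i_0$. Let $u^-$ be the point a fixed number of places before $u$, where this many points have measure between $30d$ and $31d$. The new map is $u\mapsto\varphi(u^-)$. It is injective and moves points by at most $d+d'/2\le d'$. Its domain loses measure at most $31d(3/d')^Q=31\cdot3^Q\sqrt d$.

Let $i$ be hot. The points strictly between $u^-$ and $u$ have measure at least $29d$. Remove those whose coordinate $i_0$ is within $h$ of that of $u^-$ or $u$. Measure at least $21d$ remains. By the chain property, these points have coordinate $i$ in $[u^-_i-h,\,u_i+h]$. If $u_i^->u_i-2d$, this slab has measure at most $16d$, a contradiction. Hence $\varphi(u^-)_i\le u_i-d\le u_i-\beta$.

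There are at most $2Q$ rebuilds per group. If $h$ is small enough in terms of $H$, then $d$ stays small and the total measure lost in rebuilds is at most $\delta/2$.
\end{proof}

\subsection{Discretization}\label{sec:disc}

The algorithm makes $\lceil B/\xi^2\rceil$ \emph{passes}. Each produces a policy, and we return the best. A pass receives a set $A$ of items, a set $\cG$ of scales and a number $\Lambda$. It hands $A'\supseteq A$, $\cG'\supseteq\cG$ and $\Lambda'\ge\Lambda$ to the next pass. The quantities $|\cG|$, $\Lambda$ and $W=\max(1,w(A))$ will be bounded by constants.

We may assume that all $T\in\cT_0$ are at most $C$. Let $G_T$ be the largest scale not above $\xi^2T/(16\Lambda_0B)$. In the first pass $A=\emptyset$ and $\Lambda=32\Lambda_0^2B/\xi^2$. The set $\cG$ consists of $0$, the first scale above $C$, and all the $G_T$.

\topic{Step 1. Levels and rounded sizes}
The \emph{level} of $j$ is
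\[
\rho_j=\min\{G\in\cG: m_j(G)\le\Lambda w_j\},
\]
or $\infty$ if there is no such $G$. If a play of $j$ is late because of $T$, then $\rho_j\le G_T$ in every pass.

Put $\bF=B^2/\xi+3$. Let $\kappa\le\xi/(64\Lambda\bF^2)$ be a constant power of two, and put $\Gamma=\Lambda/\kappa+1$. For an item of finite level $G$, define $\tX_j$ as follows. An outcome $X_j\in(0,\kappa G)$ is rounded at random to $0$ or $\kappa G$, preserving its mean. Other outcomes are kept. Finally, with probability $\xi w_j/B^2$ the result is replaced by $\infty$; we call this a \emph{kill}. Then
\[
p_j:=\Pr[\tX_j>0]\le\Gamma w_j .
\]
For items of infinite level put $\tX_j=X_j$.

Consider any adaptive sequence of items of finite level, of expected total weight at most $\bF$. Ignoring kills, the sum of $\tX_j-X_j$ over its items of level $G$ is a martingale. Each increment has variance at most $\kappa G^2\Lambda w_j$. Say that \emph{rounding fails} if, for some $G$, this sum ever exceeds $\lfloor G/8\rfloor$ in absolute value. Nothing is rounded unless $G>8$, so the maximal inequality gives
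\begin{equation}\label{eq:fail}
\Pr[\text{rounding fails}]\le64\kappa\Lambda\bF\le\xi/\bF .
\end{equation}

\topic{Step 2. Types and units}
Put $q=\lceil\Gamma\bF W/\xi\rceil$ and $Q=q(q+2)$. Take $\beta\le\xi/W$ from Lemma~\ref{lem:sub} with $\delta=\xi/(W|\cG|)$, and put $D=(|\cG|+1)(1+1/\beta)^Q$. Choose $\zeta>0$ small enough in terms of all preceding constants. Then choose $\eta>0$ small enough in terms of these and $\zeta$. An item is \emph{small} if $w_j\le\eta$, and \emph{large} otherwise.

Consider the following sets of small items of $A$:
\begin{equation}\label{eq:tests}
\{j:r_j(t)\ge iw_j/q\}\quad(1\le i\le q),\qquad \{j:\Pr[\tX_j>x]\le i\Gamma w_j/q\}\quad(0\le i\le q).
\end{equation}
For fixed $i$, each is a nested family as $t$ or $x$ varies. Take $q$ copies of each family of the second kind, so that there are $Q$ families in all. For each family, order the items so that all its sets are prefixes. The \emph{position} of $j$ is the weight of its predecessors divided by $W$.

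The \emph{type} of $j$ consists of $\rho_j$ and its $Q$ positions, rounded down to multiples of $\beta$. There are at most $D$ types. A type $\tau$ of total weight $w(\tau)>0$ receives $\lceil(w(\tau)+\beta W/(2D))/\zeta\rceil$ \emph{units}. Each unit stands for weight $\zeta$, so the total surplus is at most $\beta W$.

A \emph{state} $\sigma$ records a set of \emph{released} levels in $\cG$, the available large items of $A$, and the number of remaining units of each type. An item or type is released if its level is. In the initial state $\sigma_0$ nothing is released and everything is available. The set $\Sigma$ of states has constant size.

\topic{Step 3. Eras and classes}
Put
\[
N_1=5B/\eta,\qquad \theta=\xi/N_1,\qquad N_2=N_1+|\Sigma|\bF/\theta+2|\cG|/\xi,\qquad \eta'=\xi/N_2 .
\]
Let $M$ be the least power of two that is at least $W/\xi^2$. Let $n'=(|\cG|+W/\eta')(1+\log_2M)$ and $\Lambda'=\max(\Lambda,1/\eta,n'/\xi^2)$. Let $g_j$ be the least scale with $m_j(g_j)\le\Lambda'w_j$. Large items have $g_j=0$.

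Add at most $W/\eta'$ scales below $\max\cG$ to $\cG$, greedily, to obtain a set $\cB$ with the following property. For consecutive $\gamma<\gamma'$ in $\cB$, the items $j\in A$ with $\gamma<g_j<\gamma'$ weigh at most $\eta'$ in total. We call $[\gamma,\gamma')$ an \emph{era}, and these items its \emph{class}. Let $\cG'$ consist of all scales in $\bigcup_{\gamma\in\cB}[\gamma/M,\gamma]$, so that $|\cG'|\le n'$.

\subsection{The Dynamic Program}

Put $N=\lceil(B/\xi)(N_2+9|\cB|/\xi)\rceil$. Give each era a group of $4N$ consecutive \emph{stages}, in the order of the eras. Let $S$ be the number of stages, and put $\nu=\xi/S$.

We compute a table $F_k(t,\sigma)$ for $k=S,\dots,1$. It is zero for $k=S+1$ and for $t>C$. Along the way we \emph{retire} some items outside $A$. An item is \emph{spare} at stage $k$ if it is outside $A$ and was not retired at a stage above $k$.

An action leads from $(k,t,\sigma)$ to stage $k+1$. Its \emph{value} is the expectation of its reward plus the new table entry. When the new state is $\sigma'$, write
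\[
L(x)=F_{k+1}(t+x,\sigma'),\qquad \adv_j=r_j(t)+\E L(\tX_j)-L(0).
\]
There are five kinds of action.
\begin{description}
\item[Move.] Discard any units and large items, and release any levels. Releasing $G$ advances the time by $\lfloor G/8\rfloor$.
\item[Single.] Play a released large item $j$ that is spare or available in $\sigma$, with size $\tX_j$. It becomes unavailable. The value is $L(0)+\adv_j$.
\item[Unit.] Choose a released small item $j\in A$ and spend one unit of its type. Play a fictitious item, obtained from $(r_j,\tX_j)$ by multiplying the reward and the probabilities of nonzero sizes by $\zeta/w_j$. The value is $L(0)+(\zeta/w_j)\adv_j$.
\item[Batch.] Play a list of released small spare items of total weight at most $3\eta$, with sizes $\tX_j$. Stop at the first nonzero size.
\item[Window.] Choose $b\ge t$ and numbers $\Delta_\tau\ge0$ of sum at most $\zeta$, supported on unreleased types that have a unit. Run a policy from time $t$ with the true sizes. It plays only at times at most $b$, and only for positive reward. It may use spare items. At the fourth stage of a group, it may also use the unreleased items of that era's class, with expected weight at most $\Delta_\tau$ in each type. The new time is the maximum of $b$ and the last completion time. Independently, at most one unit is removed; it has type $\tau$ with probability $\Delta_\tau/\zeta$.
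\end{description}
For a window, let $f(t')$ be the expectation of $F_{k+1}(t',\cdot)$ over this removal.

At each stage we store constantly many actions. We then retire every spare item that some stored action plays with probability above $\xi/(2KS^2)$. An action plays spare items of expected weight at most $2K$, so the retired items have constant total weight. We let $A'$ be $A$ together with all retired items.

Consider a run that follows stored actions. If a spare item is played at one stage, then each later action requests it with probability at most $\xi/(2KS^2)$. Hence
\begin{equation}\label{eq:repeat}
\E[\text{weight of repeated requests for spare items}]\le\xi .
\end{equation}
The windows of such a run form a legal policy once we simulate repeated requests and all other actions. So they earn at most $\opt+\xi\le3$. A kill ends the run, so the other actions have expected total weight at most $B^2/\xi$. Thus, from any starting point, \emph{the run earns at most $\bF$ in expectation}.

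\begin{lem}\label{lem:table}
In polynomial time we can compute a table that is nonincreasing in $t$, takes values in $\nu\mathbb Z\cap[0,\bF]$, and has the following properties.
\begin{enumerate}
\item[(a)] $F_k(t,\sigma)$ is at least the value of every move. It is at most the value of some move, or of waiting until some time $t'\ge t$ and performing a stored action.
\item[(b)] $F_k(t,\sigma)+\nu$ is at least the value of every single and every unit action.
\item[(c)] Let $y_j\in[0,1]$ be supported on released small spare items, with $\sum y_jw_j\le2\eta$. Then
\[
F_k(t,\sigma)+\nu\ge L(0)+\textstyle\sum_jy_j\adv_j-3\Gamma\eta\sum_jy_jw_j .
\]
\item[(d)] For every window of value $V$, we have $F_k(t,\sigma)+\nu\ge\alpha V+(1-\alpha)f(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $k$ and $\sigma$. We first find, for a given $t$, an action whose value is at least all the right-hand sides in (b)--(d). For (b) we enumerate.

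For (c), take items with $\adv_j>0$ in decreasing order of $\adv_j/w_j$, until their weight reaches $2\eta$ or none is left. Each is reached with probability at least $1-3\Gamma\eta$. Since $\adv_j\le w_j$, the bound follows.

For (d), enumerate $\Delta$ on an inverse polynomial grid. The function $f$ has constantly many steps, and it is enough to try for $b$ their right ends and $C$. At most one play ends after $b$. Hence a window has value $f(b)+\E\sum r'_j(t')$, summed over its plays, where
\[
r'_j(t')=r_j(t')+\E f(\max(b,t'+X_j))-f(b)\qquad(t\le t'\le b).
\]
This is nonincreasing in $t'$. It remains so after we subtract a price $\lambda_\tau w_j$ from the items of each type $\tau$ and take the positive part. Apply the $\alpha$-algorithm to these rewards, and simulate its plays of zero reward. Lemma~\ref{lem:mix} then gives a policy that obeys the bounds $\Delta_\tau$ and has $\E\sum r'_j\ge\alpha(V-f(b))$.

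The largest right-hand side in (b)--(d) is nonincreasing in $t$. Indeed, those in (b) and (c) are, up to a constant term, nonnegative combinations of rewards and entries of $F_{k+1}$, and a window may begin by idling.

For each multiple $v\le\bF$ of $\nu$ that the procedure achieves at time $0$, use binary search to find a time $t_v$ at which it achieves $v$, such that $t_v=C$ or it fails at $t_v+1$. Store the action found at $t_v$. If some right-hand side is at least $v$ at a time $t\le C$, then $t\le t_v$. Define $F_k(t,\sigma)$ as the maximum of the values of all moves and of all $v$ with $t\le t_v$. By the bound preceding the lemma, no action has value above $\bF$. All the claims follow.
\end{proof}

\subsection{From the Table to a Policy}

\begin{lem}\label{lem:real}
Each pass yields a policy of value at least $F_1(0,\sigma_0)-O(\xi)$.
\end{lem}

\begin{proof}
The policy keeps a nominal triple $(k,t,\sigma)$ and follows the actions of Lemma~\ref{lem:table}(a). It generates $\tX_j$ from $X_j$ with its own coins. Waiting and releasing advance only the nominal time. Repeated requests for spare items are simulated, which costs $\xi$ by~\eqref{eq:repeat}. For now, credit each play with its reward at the nominal time. We must replace the fictitious items.

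When a level is released, start the algorithm of Lemma~\ref{lem:sub} on its remaining units. A unit is placed at the rounded position vector of its type, with measure $\zeta/W$. A slab of width $h\ge\beta$ has measure at most $h+\beta+\eta/W+\beta\le4h$. There are constantly many units, so the algorithm can be implemented by brute force.

A unit action defines $Q$ \emph{tests}, one from each family in~\eqref{eq:tests}. In the first kind we use the current $t$. In the $l$th copy of the second kind we use $x_l=\max\{x:L(x)\ge l\bF/q\}$, or the empty set if there is no such $x$. Let $z_i$ be the weight of the items passing test $i$, divided by $W$.

From one unit action to the next, $t$ does not decrease. Also $L$ does not increase pointwise. This follows from Lemma~\ref{lem:table}(a), since moves lead from the earlier state to the later one in no more than the elapsed time. So $z$ is nonincreasing.

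Suppose that the action names item $j$, and its unit is answered by $v$. Then every item $j'$ of the type of $v$ passes all the tests that $j$ passes. We have
\[
L(0)-\E L(\tX_j)=\int_0^{L(0)}\Pr[L(\tX_j)<u]\,du .
\]
The integrand is monotone and at most $\Gamma w_j$, and it equals $\Pr[\tX_j>x_l]$ at $u=l\bF/q$. Comparing Riemann sums gives
\[
\adv_{j'}/w_{j'}\ge\adv_j/w_j-O(\Gamma\bF/q).
\]
Take unused items of the type of $v$ with total weight in $(\zeta-\eta,\zeta]$, and play them until the first nonzero rounded size. Each is reached with probability at least $1-\Gamma\zeta$, and $|\adv_{j'}|\le\Gamma\bF w_{j'}$. So the value falls short of that of the unit action by $\zeta\cdot O(\Gamma\bF)(1/q+\Gamma\zeta+\eta/\zeta)$. Over at most $2W/\zeta$ units this is $O(\xi)$.

If the request is not answered, or the type has unused weight below $\zeta$, we play nothing and lose at most $\zeta$. Unanswered requests cost at most $\xi$ in total. Shortages in type $\tau$ cost at most its surplus, plus $\zeta$, plus the positive part of
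\[
(\text{weight of type $\tau$ played in windows})-\zeta\cdot(\text{units of type $\tau$ removed by windows}).
\]
A class weighs at most $\eta'\le\zeta$. So each window adds to this difference a term of nonpositive mean and variance at most $2\zeta\Delta_\tau$. The $\Delta_\tau$ have expected sum at most $2W$. Thus shortages cost $\beta W+O(D\sqrt{\zeta W})=O(\xi)$.

Finally, the real time is at most the nominal time unless rounding fails, because $\lfloor G/8\rfloor$ was set aside for each released level $G$. The expected credit from any point on is at most $\bF$, as before. By~\eqref{eq:fail}, failures cost $O(\xi)$.
\end{proof}

\subsection{Analysis}

Fix $\pi$ as in Lemma~\ref{lem:weights}. We show that the table is large in some pass.

Run $\pi$, and independently mark each play as \emph{skipped} with probability $\xi$. The marks do not affect $\pi$. The \emph{slack} at any moment is the idle time so far plus the total size of the skipped plays so far. For $G>0$, the skipped plays made at slack below $G$ satisfy $\sum\min(X_j/G,1)\le2$. Therefore
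\begin{equation}\label{eq:slack}
\E\sum_{\text{plays at slack}<G}\min(X_j/G,1)\;=\;\E\sum_{\text{plays at slack}<G}m_j(G)\;\le\;2/\xi .
\end{equation}

Let $\rho'_j\le\rho_j$ be the level of $j$ defined by $\cG'$ and $\Lambda'$. A play of $j$ at slack $g$ is \emph{bad} for a pass if one of the following holds.
\begin{enumerate}
\item[B1.] $j\in A'\setminus A$.
\item[B2.] $\rho'_j\le g<\rho_j$.
\item[B3.] $g<G\le g_j$ for some $G\in\cG'$.
\item[B4.] An earlier play, made at slack $g_0$, had a size $X>g$ such that $(g_0,X]$ meets $\cG'$ but not $\cG$.
\end{enumerate}

\begin{lem}\label{lem:bad}
In some pass, the expected weight of the bad plays is $O(\xi)$.
\end{lem}

\begin{proof}
In B3, the minimality of $g_j$ gives $m_j(G)\ge\Lambda'w_j/2$. By~\eqref{eq:slack}, these plays have expected weight at most $4|\cG'|/(\xi\Lambda')\le4\xi$ in every pass.

A play satisfies each of B1 and B2 in at most one pass. Each earlier play can witness B4 in at most one pass. If $i$ earlier sizes exceed $g$, then none of the $i$ largest earlier sizes was skipped. Given the run of $\pi$, this has probability $(1-\xi)^i$. So a play satisfies B4 in at most $1/\xi$ passes in expectation. Summed over all passes, B1, B2 and B4 have expected weight at most $B(2+1/\xi)$. Now average over the passes.
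\end{proof}

Fix this pass. We follow the run of $\pi$ with a path $(k,t,\sigma)$ through the table, starting at $(1,0,\sigma_0)$. The run is divided into \emph{rounds}. We also keep a number $\hat g$, defined below, which is at least the slack. A play of $j$ that is not skipped is classified before its size is seen:
\begin{itemize}
\item It is \emph{dropped} if it is bad. It is also dropped if $j\in A$, $\rho_j>\hat g$, and the current round is not the first one since the slack entered its present era.
\item Otherwise, if $\rho_j\le\hat g$, it is \emph{direct} with probability $(1+\alpha)/2$, and \emph{declined} with the remaining probability.
\item Otherwise it is \emph{delegated}.
\end{itemize}

Suppose that a play at slack $g\in[\gamma,\gamma')$ is not bad and has $\rho_j>g$. By B2 and B3, there are consecutive $G_1<G_2$ in $\cG'$ with $G_1\le g<G_2$ and $G_1<g_j<G_2$. In particular $G_1,G_2$ are not consecutive scales, while $\cG'$ contains all scales in $[\gamma'/M,\gamma']$. Hence
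\begin{equation}\label{eq:class}
j\text{ is small},\qquad \gamma<g_j<\gamma',\qquad g<\gamma'/M,\qquad \gamma'/M\in\cG' .
\end{equation}
So a delegated item is either spare at every stage, or belongs to the class of the current era.

\topic{Rounds:}
A round takes the next four stages in the group of the current era $[\gamma,\gamma')$. It begins with a move that releases all levels up to $\hat g$. Let $(k,t,\sigma)$ be the result. If the next event is a direct play of a large item, the round consists of that single action. Otherwise let $b$ be the largest integer in $[t,t+\gamma'/4]$ such that
\begin{equation}\label{eq:b}
F_{k+3}(t,\sigma')-F_{k+3}(b,\sigma')\le\theta\quad\text{for all }\sigma'\in\Sigma .
\end{equation}
Let $Y$ be the total size of the delegated plays of the round so far. The round ends as soon as one of the following happens. The first case that applies determines the new time $t'$.
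\begin{enumerate}
\item[R1.] A direct play has $\tX_j>0$. Then $t'=t+\tX_j$.
\item[R2.] $t+Y>b$. Toss a coin with heads probability $\alpha$. On heads $t'=t+Y$, and on tails $t'=b+1$.
\item[R3.] The slack leaves the era. Then $t'=b$.
\item[R4.] The direct and delegated plays of the round reach weight $\eta$, or the next play is direct and large, or $\hat g$ reaches an unreleased level, or $\pi$ stops. Then $t'=t$.
\end{enumerate}
Call a play \emph{saved} if it is dropped, declined, or causes R2 with tails. We define $\hat g$ as the maximum of the slack and of all $G\in\cG$ such that some saved play, made at slack below $G$, had size at least $4G$.

It remains to define the new state. Condition on the history at the start of the round. Let $y_j$ be the probability that $j$ is played directly in the round. Let $\Delta^0_\tau$ and $\Delta_\tau$ be the expected weights of the direct and the delegated plays of type $\tau$. Put $P_\tau=\sum_{j\in\tau}y_jp_j$ and $P_A=\sum_\tau P_\tau$. We make two removals, each of at most one unit.
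\begin{itemize}
\item If R1 is caused by an item of type $\tau$, the first removal takes a unit of type $\tau$. If no item of $A$ causes R1, it takes a unit of type $\tau$ with probability $(\Delta^0_\tau/\zeta-P_\tau)/(1-P_A)$, using fresh coins. Overall it takes type $\tau$ with probability $\Delta^0_\tau/\zeta$.
\item The second removal independently takes type $\tau$ with probability $\Delta_\tau/\zeta$.
\end{itemize}

We \emph{abort} at the end of a round if there was a kill, if rounding has failed, if some type has fewer than two units left, or if $N$ rounds have been used.

\begin{lem}\label{lem:count}
The expected number of rounds ending by R4 is at most $N_1$. The probability of aborting is $O(\xi/B)$. The expected weight of the dropped plays is $O(\xi)$.
\end{lem}

\begin{proof}
Single rounds and rounds ending by R1 or R4 number at most $3B/\eta+\Gamma B+|\cG|+1\le N_1$ in expectation.

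Call an R2 round \emph{long} if $b=t+\lfloor\gamma'/4\rfloor$, and \emph{short} otherwise. The quantity $\sum_{\sigma'}F_{k+3}(t,\sigma')$ never increases from round to round. By the maximality of $b$, it falls by more than $\theta$ after a short round. So there are at most $|\Sigma|\bF/\theta$ short rounds. A long round has $Y>\gamma'/4$, so by~\eqref{eq:slack} each era has at most $8/\xi$ of them in expectation. Each era has at most one R3 round. By Markov's inequality, $N$ rounds are used with probability at most $\xi/B$.

Kills and rounding failures each have probability at most $\xi/B$. For a type $\tau$, consider $\zeta$ times the number of removed units, minus the weight of its direct and delegated plays. This is a martingale over the rounds, with total variance $O(\zeta B)$. The weight played is at most $w(\tau)$, so the type runs low only if the martingale exceeds $\beta W/(4D)$. For small $\zeta$, this happens to some type with probability at most $\xi/B$.

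Now consider a dropped play that is not bad. By~\eqref{eq:class}, its item is in the class of the current era, and the first round of that era ended while the slack was below $G=\gamma'/M$. Suppose that this round was long and all its delegated sizes were below $G$. Then $\sum\min(X_j/G,1)\ge M/4$ over plays at slack below $G$. By~\eqref{eq:slack} this has probability at most $8/(\xi M)$ for each era. So it costs at most $8W/(\xi M)\le8\xi$ in total.

Suppose instead that the round was long and had a size $X\ge G$, played at slack $g_0$. Then $G\in(g_0,X]$. Since B4 does not hold, $(g_0,X]$ meets $\cG$. By~\eqref{eq:slack}, the expected number of such plays is at most $2|\cG|/\xi$. Together with first rounds that are not long, this affects at most $N_2$ classes in expectation. Their weight is at most $N_2\eta'=\xi$. Lemma~\ref{lem:bad} covers the bad plays.
\end{proof}

\begin{lem}\label{lem:time}
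At the start of each round, after the move, $t$ is at most the current time of $\pi$.
\end{lem}

\begin{proof}
Let $g$ be the slack. The time of $\pi$ is $g$ plus the sizes of all plays that were not skipped. The time $t$ is charged at most the sizes of the direct and delegated plays, plus three further amounts. Releases and rounding errors each add at most $\sum_{G\le\hat g}G/8\le\hat g/4$. Rounds ending by R3 add at most $\sum_{\gamma'\le g}\gamma'/4\le g/2$. These sums run over distinct scales. This proves the claim if $\hat g=g$.

Otherwise some saved play, made at slack below $\hat g\in\cG$, had size at least $4\hat g$. If it was dropped or declined, it was not charged. If it caused R2 with tails, its round was charged at most $\hat g/4+1$. Either way, at least $2\hat g$ of its size was not charged, which suffices.
\end{proof}

Let the \emph{credit} of a round be the reward of its direct plays plus $\alpha$ times the reward of its delegated plays, both as earned by $\pi$.

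\begin{lem}\label{lem:round}
Condition on the start of a round, and let $(t',\sigma')$ be its outcome. Then
\[
F_k(t,\sigma)\ge\E[\text{\rm credit}+F_{k+3}(t',\sigma')]-3\nu-\theta\Pr[\text{\rm R4}]-O(\Gamma^2\bF\eta)\textstyle\sum_jy_jw_j .
\]
\end{lem}

\begin{proof}
For a single round this follows from Lemmas~\ref{lem:table}(b) and~\ref{lem:time}. Consider any other round. Its direct and delegated plays weigh at most $2\eta$. Let
\[
V_j=y_jr_j(t)+\E[F_{k+3}(t',\sigma');\ j\text{ causes R1}]\le(1+\Gamma\bF)y_jw_j .
\]
Put $P_0=\sum_{j\notin A}y_jp_j$ and $P=P_A+P_0=\Pr[\text{R1}]\le2\Gamma\eta$. Let $\sigma_1$ be the state after the first removal, given that no item of $A$ causes R1. By Lemma~\ref{lem:table}(a), table entries do not increase when we advance the stage or discard units.

At stage $k$, take the unit action for $j\in A$ with probability $y_jw_j/\zeta$, and the empty move otherwise. Averaging Lemma~\ref{lem:table}(a,b) gives
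\[
F_k(t,\sigma)+\nu\ge\textstyle\sum_{j\in A}V_j+(1-P_A)\,\E F_{k+1}(t,\sigma_1).
\]
Direct items outside $A$ are spare by B1. So Lemma~\ref{lem:table}(c) gives
\[
\E F_{k+1}(t,\sigma_1)+\nu\ge\textstyle\sum_{j\notin A}V_j+(1-P_0)\,\E F_{k+2}(t,\sigma_1)-3\Gamma\eta\sum_jy_jw_j .
\]

At stage $k+2$, consider the window that follows $\pi$ through the round and plays only the delegated items. It samples all other sizes privately, without spending time. This window is allowed by~\eqref{eq:class} and the dropping rule. By Lemma~\ref{lem:time}, each of its plays earns at least as much as in $\pi$. Let $R$ be the delegated reward of $\pi$ in the round. Let $\bar f$ be the average of $F_{k+3}$ over $\sigma_1$ and the second removal. By Lemma~\ref{lem:table}(d),
\[
\E F_{k+2}(t,\sigma_1)+\nu\ge V:=\alpha\,\E\bigl[R+\bar f(\max(b,t+Y))\bigr]+(1-\alpha)\bar f(b).
\]
We have $0\le V\le\bar f(b)+2\eta$. On R1 we have $t+Y\le b$, and outside R1 the removals use fresh coins. By the definition of $t'$ and~\eqref{eq:b},
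\[
(1-P)V\ge V-P\bar f(b)-2\eta P\ge\alpha\E R+\E[F_{k+3}(t',\sigma');\ \text{not R1}]-\theta\Pr[\text{R4}]-2\eta P .
\]
Combine the four displayed bounds, using $(1-P_A)(1-P_0)\ge1-P$. The leftover terms $P_A\sum_{j\notin A}V_j$ and $2\eta P$ are within the stated error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:late}]
Sum Lemma~\ref{lem:round} over the rounds. The errors total at most $S\nu+\theta N_1+O(\Gamma^2\bF\eta B)=O(\xi)$. So $F_1(0,\sigma_0)$ is at least the expected total credit minus $O(\xi)$.

Skipped plays, dropped plays and plays after an abort have expected weight $O(\xi)$. Every other play is credited, in expectation, with a fraction $\alpha$ of its reward. It gets a further fraction $(1-\alpha)/2$ if $\rho_j\le\hat g$.

Consider a play that is late because of $T$, so that $\rho_j\le G_T$. If its slack is at least $G_T$, then $\rho_j\le\hat g$. Otherwise the earlier sizes sum to at least $T/2$. If all of them are below $4G_T$, then
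\[
\sum_{\text{plays at slack}<G_T}\min(X_i/G_T,1)\ge T/(8G_T)\ge2\Lambda_0B/\xi^2 .
\]
By~\eqref{eq:slack}, this happens for some $T\in\cT_0$ with probability at most $\xi/B$, and we ignore such runs.

Condition on the run of $\pi$ and the skip marks, and take the first play of size at least $4G_T$. It was not skipped. Its era ends at or below $G_T$, so if it is delegated, it causes R2. Whichever way it is classified, it is therefore saved with probability at least $(1-\alpha)/2$, unless we have already aborted. Once it is saved, $\hat g\ge G_T$.

Hence the expected credit is at least $\alpha R(\pi)+\frac{(1-\alpha)^2}{4}R^{\rm late}(\pi)-O(\xi)$. Lemma~\ref{lem:real} completes the proof.
\end{proof}

\section{Cutting the Time Axis}\label{sec:cut}

We now prove Theorem~\ref{thm:boost}. We use Section~\ref{sec:late} only through Theorem~\ref{thm:late}, and we reuse its letters. Fix $\alpha\in[1/8,1-\e]$, and put
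\[
c=(1-\alpha)^2/4,\qquad a=(1+\alpha)/2,\qquad v_0=\alpha(1-a).
\]
From here on, $O(\cdot)$ and $\Omega(\cdot)$ hide constants that depend only on $\e$. Note that $a-\alpha-c=\Omega(1)$. Let $I_1$ be a perfect square that is large in terms of $\e$, and put
\[
\theta=2^{-4I_1},\quad \xi=\theta^2,\quad H=10I_1,\quad g=8I_1,\quad M=g/\xi,\quad I_2=\xi^{-2},\quad H^*=3I_2+M+5 .
\]

We are given a vector $x\ge0$ that satisfies~\eqref{eq:P} and has $r\cdot x\ge\opt/2$. It need not come from a policy. We will find either a policy of value $(\alpha+\Omega(\theta))\,r\cdot x$, or a \emph{separator}. A separator is a linear inequality that holds for the marginals of every policy and that $x$ violates. After normalizing $r\cdot x=1$, its coefficients must be polynomially bounded, and the violation at least an inverse polynomial.

Our separators have the form $u\cdot x\le u_0$ with $u\ge0$. So a separator for a vector below $x$ is also a separator for $x$.

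\subsection{Rounding on One Interval}

\begin{lem}\label{lem:cell}
Fix a constant $\Lambda$. Let $t_0\le t_1<t_2$ be scales with $t_1\ne1$, and let
\[
v\ge\max\Bigl(v_0,\ 1-\sum_{j,\,t<t_0}x(j,t)\Pr[X_j\ge t_2]\Bigr).
\]
Let $0\le x''\le x'\le x$ be supported on $[t_1,t_2)$, and let $s\ge r\cdot x'$ lie between an inverse polynomial and $1$. Let $\cT_0$ be a set of at most $\Lambda$ times. Suppose that each $(j,t)$ in the support of $x''$ has some $T\in\cT_0$ with $T\le t/2$ and $m_j(T)\le\Lambda r_j(t)/s$. Put $z=(\alpha x'+cx'')/v$.

Then in polynomial time we find either a separator or a policy with the following properties. It starts at time $t_1/2$ and plays only before $t_2$. It plays $j$ with probability at most $\sum_tz(j,t)$. Its expected rewards $R_j$ from the items satisfy
\[
\sum_j\Bigl(\sum_tr_j(t)z(j,t)-R_j\Bigr)^+=O(\xi s).
\]
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:mix} with multipliers $\mu_j\in[0,1]$ for the rewards and large multipliers $\lambda_j$ for the probabilities. Consider the instance that starts at $t_1/2$, with rewards $r'_j(t)=(\mu_jr_j(t)-\lambda_j)^+$ before $t_2$ and zero afterwards. Put $s'=s/(\alpha v_0)$. It suffices to find a policy of value at least $r'\cdot z-3\xi s'$ for this instance, and to simulate its plays of zero reward.

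Run the $\alpha$-algorithm. If it earns at least $s/v_0\ge r'\cdot z$, we are done. Otherwise the optimum is at most $s'$. Let $U$ be the set of $(j,t)$ in the support of $x''$ with $r'_j(t)\ge\xi r_j(t)$. Apply Theorem~\ref{thm:late} to the rewards $r'/s'$, with $\Lambda_0=\Lambda/(\xi\alpha v_0)$. Plays in $U$ are late, since $T\le t-t_1/2$. Let $V$ be the $r'$-value of the result.

The marginals $x^*$ of every policy satisfy
\begin{equation}\label{eq:sep}
\sum_{j,\ t_1\le t<t_2}\bigl(\alpha+c\mathbf 1_U(j,t)\bigr)r'_j(t)\,x^*(j,t)\le\Bigl(1-\sum_{j,\,t<t_0}x^*(j,t)\Pr[X_j\ge t_2]\Bigr)(V+\xi s').
\end{equation}
Indeed, the first factor on the right is the probability that no play before $t_0$ has size at least $t_2$. Only on this event can the policy play in $[t_1,t_2)$. Sample its history up to $t_1$ conditioned on this event, idle, and follow it from there. This is a policy for our instance, so Theorem~\ref{thm:late} gives~\eqref{eq:sep}.

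At $x$, the left side of~\eqref{eq:sep} is at least $v\,r'\cdot z-\xi s$, and the right side is at most $v(V+\xi s')$. So if $V<r'\cdot z-3\xi s'$, then $x$ violates~\eqref{eq:sep} by at least $\xi s$.
\end{proof}

\subsection{Discretization}

\topic{Step 1. Epochs}
Split the residues modulo $M$ into runs of $g$ consecutive ones. For one run, delete all entries of $x$ in the intervals $[2^i,2^{i+1})$ with $i$ in that run. The cheapest run costs at most a fraction $\xi$ of $r\cdot x$. At a further cost $\xi$, delete the entries whose contribution is below an inverse polynomial. Rescale the rewards so that $r\cdot x=1$.

The maximal undeleted time intervals that contain an entry are the \emph{epochs} $[t_k,t'_k)$. They satisfy
\[
t_k\ge2^gt'_{k-1},\qquad t'_k\le2^M\max(t_k,1).
\]

\topic{Step 2. The clock}
Arrange the entries along $[0,1)$ in order of time, giving $(j,t)$ an interval of length $r_j(t)x(j,t)$. We call $[0,1)$ the \emph{clock}. A point $y$ has an item $j(y)$ and a reward $r(y)$. A set of clock points defines a vector below $x$, in which $dy$ has mass $dy/r(y)$. The reward of this vector is the measure of the set.

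Epoch $k$ occupies an interval $E_k$. For $y\in E_k$ put $E(y)=E_k$ and $T(y)=t_k/2$. For $y<0$ put $T(y)=0$. The \emph{lateness} of $y$ is
\[
d(y)=\sup\{d>0:\ d\cdot m_{j(y)}(T(y-d))\le r(y)\}\in(0,\infty].
\]
The product in this definition is nondecreasing in $d$.

A \emph{jump} is an entry $(j,t)$ of some epoch $k$ together with an outcome $X\ge t'_k$ of $X_j$. Its \emph{mass} is $x(j,t)\Pr[X_j=X]$. Its \emph{interval} is $E_k\cup\dots\cup E_{k'}$, where $k'$ is the first epoch with $t'_{k'}>X$, or the last epoch if there is none. A jump from an epoch before $k$ contains $E_k$ exactly when $X\ge t'_{k-1}$. By~\eqref{eq:P}, the jumps containing a given point have total mass at most $2$.

For $y\in[0,1)$, define the \emph{activity} at resolution $u$ by
\[
\act(y,u)=\mathbf 1(|E(y)|\ge u)+\mathbf 1(d(y)\ge u)+(\text{mass of jumps of length}\ge u\text{ containing }y).
\]
It is at most $4$, and we set it to zero outside $[0,1)$.

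\topic{Step 3. A local length scale}
Different parts of the clock must be cut at different resolutions. Given a positive function $s$, write
\[
\cA(i)=\int_0^1\act(y,2^{-i}s(y))\,dy=\cE(i)+\cL(i)+\cJ(i),
\]
where the three terms come from epochs, lateness and jumps. Each is nondecreasing in $i$.

\begin{lem}\label{lem:scale}
We can compute a $\frac14$-Lipschitz function $s$, bounded below by an inverse polynomial, such that the following hold for some $\Theta\ge\theta$.
\begin{enumerate}
\item[(a)] $\cA(H-2)\le3\Theta$ and $\cA(H+1)\ge\Theta/9$.
\item[(b)] Let $u=2^{-3I_1}s(y)$. If $\act(\cdot,u)\ge\delta$ on an interval of length $u$ containing $y$, then $\delta\le2^{3-I_1}$.
\item[(c)] $\cE(i)\le2\cL(i+M+5)$ for all $i\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a dyadic interval $Q\subseteq[0,\infty)$ \emph{active} if $\int_Q\act(y,2^{-H}|Q|)\,dy\ge\theta|Q|$. Every dyadic subinterval of $[0,1)$ shorter than all the $E_k$ is active, and very long intervals are not. So there are polynomially many maximal active intervals, and they cover $[0,1)$. Define
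\[
s(y)=\max_{Q\text{ maximal active}}\bigl(|Q|-\tfrac14\operatorname{dist}(y,Q)\bigr).
\]
A dyadic interval containing $y$ and longer than $s(y)$ is inactive.

(a) Suppose that a maximal active $Q$ contains $[0,1)$. Then $s=|Q|$ on $[0,1)$. The claim holds with $\Theta=\theta|Q|$, since $Q$ is active and its parent is not.

Otherwise $s\le1/2$, and we take $\Theta=\theta$. For each $y$, the dyadic interval $Q\ni y$ with $s(y)<|Q|\le2s(y)$ is inactive and lies in $[0,1)$. On it we have $|Q|/4\le s\le5|Q|/4$. So each point lies in at most three such intervals, and $\cA(H-2)\le3\theta$.

Call a maximal active $Q$ \emph{dominant} if $s\le2|Q|$ on $Q$. If $Q$ is not dominant, some longer maximal active $Q'$ is at distance less than $4|Q'|-8|Q|$ from it. Then the concentric dilates satisfy $9Q\subseteq9Q'$. Iterating, we see that the dilates of the dominant intervals cover $[0,1)$. The dominant intervals are disjoint, and each contributes at least $\theta|Q|$ to $\cA(H+1)$.

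(b) The interval meets at most two dyadic intervals whose length is in $(2s(y),4s(y)]$. Both are inactive, and $2^{2-H}s(y)\le u$. Hence $\delta u\le8\theta s(y)$.

(c) If $E_k$ contributes to $\cE(i)$, then $s\le2^{i+1}|E_k|$ on $E_k$. By~\eqref{eq:P},
\[
\int_{E_k}\frac{m_{j(y)}(t_k/2)}{r(y)}\,dy\le2^{M+1}\sum_{j,\,t<t'_k}x(j,t)\,m_j(t'_k)\le2^{M+2}.
\]
So the integrand is at most $2^{M+4}/|E_k|$ on three quarters of $E_k$. Such a point has $d(y)\ge2^{-M-4}|E_k|$, unless it is within that distance of the left end. Hence half of $E_k$ counts in $\cL(i+M+5)$.
\end{proof}

\subsection{Our Algorithm}

We run the following construction for $I=I_1$ and for $I=I_2$. Put $h=\sqrt I$. Choose $i$ uniformly from $\{I+1,\dots,2I\}$, and put $\ell(y)=2^{-i}s(y)$. Choose $\omega$ uniformly from $[0,1)$, and \emph{cut} the clock at all points $z$ with $\int_0^zdy/\ell(y)\in\omega+\mathbb Z$.

The cuts divide the clock into \emph{blocks}. The block containing $y$ has length at most $2\ell(y)$, and $\ell$ varies on it by a factor of at most $2$. Given $i$, for every interval $J\ni y$ and every function $\phi\ge0$,
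\begin{equation}\label{eq:cuts}
\Pr[J\text{ contains a cut}]\le2|J|/\ell(y),\qquad \E\sum_{\text{cuts }z}\ell(z)\phi(z)=\int_0^1\phi .
\end{equation}

The epochs lying wholly in one block form a \emph{cell} $Z$, and $|Z|$ denotes the length of the block. Let $y$ be a point of $Z$, and consider the jumps from epochs before $Z$ that contain $y$. Let $\cov(y)=\cov_Z$ be the mass of those whose outcome is at least $t'_k$ for all epochs $k$ of $Z$. Let $\prt(y)$ be the mass of the others. The point $y$ is
\begin{itemize}
\item \emph{floating} if $d(y)>2^{h+1}\ell(y)$ and $\cov(y)+\prt(y)\le(1-a)/2$;
\item \emph{blocked} if $d(y)>2^{h+1}\ell(y)$ and it is not floating;
\item \emph{native} if $d(y)<2^{-h}\ell(y)$ and $[y-2d(y),y]$ contains no cut.
\end{itemize}
We use only floating and native points.

A floating point has $d(y)>2^h|Z|$. So for every epoch $k$ of its cell,
\begin{equation}\label{eq:float}
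m_{j(y)}(t_k/4)\le2m_{j(y)}(t_k/2)\le2^{1-h}r(y)/|Z| .
\end{equation}

Call a native point \emph{late} if $d(y)\ge2^{-H^*}s(y)$. Then $d(y)>2^{-H^*}|Z|$. Divide the block into $2^{H^*}$ equal parts, and let $\cT_0$ hold the values of $T(\cdot)$ at their left ends. The part containing a late point $y$ gives a $T\in\cT_0$ with $T\le T(y)$ and $m_{j(y)}(T)\le2^{H^*}r(y)/|Z|$.

For each epoch $k$ of $Z$, apply Lemma~\ref{lem:cell} as follows. The three scales are the start of $Z$, the start of epoch $k$, and the end of $Z$. The vector $x'$ consists of the native points of $Z$ in epoch $k$ or later, and $x''$ of the late ones among them. We take $s=|Z|$, $\Lambda=2^{H^*}$ and
\[
v=\max\bigl(1-\cov_Z,\ (1-a\,\cov_Z)(\alpha+c)/a\bigr)\ge v_0 .
\]
If a separator is found, we stop. Otherwise we obtain policies $\pi_{Z,k}$.

\topic{The policy:}
Visit the cells in order, and do the following in cell $Z$.
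\begin{enumerate}
\item \emph{Enter} at the first epoch $k$ of $Z$ such that the current time is at most $t_k/4$. If there is none, go to the next cell.
\item Scan the floating entries of $Z$ in epoch $k$ or later. If the item of an entry is unused, play it with a precomputed probability. This probability is chosen so that the entry is played, overall, with probability exactly $a$ times its floating mass. If the time exceeds $t_k/2$, we \emph{overflow} and go to the next cell.
\item Wait until $t_k/2$ and run $\pi_{Z,k}$, simulating items that are already used. Omit this step at random as needed, starting with the latest entry epochs, so that it is run with probability at most $1-a\,\cov_Z$.
\end{enumerate}
Waiting that is not followed by a play or a simulation in step 3 is left out.

\begin{lem}\label{lem:inv}
The probabilities in step 2 exist. In each cell, item $j$ is played or simulated with probability at most $a$ times its mass in that cell.
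\end{lem}

\begin{proof}
We use induction along the policy. Let $y$ lie in epoch $k$ of $Z$. All plays of earlier cells start before $t'_{k-1}$, and $2t'_{k-1}\le t_k/4$. So we fail to enter by epoch $k$ only if one of them has size at least $t'_{k-1}$. This has probability at most $a(\cov(y)+\prt(y))$.

Let $f_Z\le|Z|$ be the measure of the floating points of $Z$. An overflow requires the sizes in step 2 to sum to more than a quarter of the start of the entry epoch. By~\eqref{eq:float} and Markov's inequality, it has probability at most $o_Z=2^{1-h}f_Z/|Z|\le(1-a)/2$.

For a floating entry of mass $\mu$, the item has been used before with probability at most $a(1-\mu)$. So the entry can be played with probability at least $1-(1-a)-a(1-\mu)=a\mu$, as required. Step 3 requests $j$ with probability at most $(1-a\,\cov_Z)(\alpha+c)/v\le a$ times its native mass.
\end{proof}

\subsection{Analysis}

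Put $\cL^*=\cL(H^*)$. Let $\mathsf{Bl}$ be the expected measure of the blocked points. For $H'\ge3I$, put
\[
\mathsf{Err}=\cE(3I)+\cA(H')/\sqrt I+2^{2I-H'}+\xi .
\]

\begin{lem}\label{lem:value}
The points that are neither floating nor native have expected measure $\mathsf{Bl}+O(\mathsf{Err})$. If no separator is found, the value of the policy is at least a quantity that depends only on $i$ and $\omega$, is at most $O(1)$, and has expectation at least
\[
\alpha+c\cL^*+\Omega\Bigl(\E\int_{\rm native}\cov(y)\,dy\Bigr)-O(\mathsf{Bl}+\mathsf{Err}).
\]
\end{lem}

\begin{proof}
Floating points earn at least $a\ge\alpha+c$ times their measure. Let $y$ be a native point of epoch $k$. By the proof of Lemma~\ref{lem:inv}, step 3 is run with an entry epoch at most $k$ with probability at least $1-a\,\cov_Z-\prt(y)-o_Z$. Moreover,
\[
\frac{1-a\,\cov_Z}{v}=\min\Bigl(\frac{1-a\,\cov_Z}{1-\cov_Z},\ \frac a{\alpha+c}\Bigr)\ge1+\Omega(\cov_Z).
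\]
Let $x^<(y)$ be the mass of item $j(y)$ in the cells before that of $y$. It bounds the probability that the item was used in those cells. The item may also have been used in step 2 of the same cell, if it has floating points there. We exclude this. A floating point $y'$ of the same item has $r(y')\ge2^h|Z|\,m_j(T(z))$, where $z$ is the left end of the block. More precisely, its definition gives $r(y')\ge2^{h+1}\ell(y')m_j(T(z))$, while a native point has
\begin{equation}\label{eq:native}
r(y)<2d(y)\,m_{j}(T(y-2d(y)))\le2^{2-h}\ell(z)\,m_{j}(T^-(z)).
\end{equation}
Here $T^-(z)=T(z)$ if $z$ is a cut, and $T^-(0)=0$; the bound on $r(y')$ also holds with $T^-(z)$. Hence $r(y)\le2^{2-2h}r(y')$. Each item has total mass at most $1$, so the native reward lost to step 2 is $O(2^{-2h}f_Z)$.

The guarantee of Lemma~\ref{lem:cell} is item by item, so a used item costs only its own target reward. Therefore the value is at least
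\begin{multline*}
\int_{\text{floating or native}}\bigl(\alpha+c\,\mathbf 1(d(y)\ge2^{-H^*}s(y))\bigr)dy+\Omega\Bigl(\int_{\rm native}\cov\Bigr)\\
-O\Bigl(\xi+2^{-h}\sum_Zf_Z+\int\prt+\int_{\rm native}x^<\Bigr).
\end{multline*}
We have $\sum_Zf_Z\le\cA(H')$. It remains to bound the unused points and the last two integrals.

We use two facts about an epoch, a lateness or a jump of length $u$ at a point $y$.
\begin{enumerate}
\item[(i)] The event $2^{-h}\ell(y)\le u\le2^{h+1}\ell(y)$ has probability $O(h/I)=O(1/\sqrt I)$. It is possible only if the object is counted at $y$ in $\cA(H')$.
\item[(ii)] Consider the event that $u<2^{-h}\ell(y)$ and a given interval of length at most $2u$ around $y$ contains a cut. By~\eqref{eq:cuts} it has probability $O(2^{-h})$. If the object is not counted at $y$ in $\cA(H')$, the probability is $O(2^{2I-H'})$.
\end{enumerate}
Integrated over $y$ and the objects, both kinds of event contribute $O(\mathsf{Err})$.

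\emph{Unused points.} Points whose epoch contains a cut are counted in $\cE(3I)$ or covered by (ii). Any other point that is not floating, blocked or native is covered by (i) or (ii) with $u=d(y)$. This proves the first claim.

\emph{The integral of $\prt$.} A jump $J$ counted in $\prt(y)$ contains a cut and ends in the block of $y$. If $|J|\le2^{h+1}\ell(y)$, use (i) or (ii). Otherwise $y$ is within $2^{-h}|J|$ of the right end of $J$. In that case $s\le2^{2I}|J|$ on $J$, so $J$ is counted in $\cA(H')$ along its whole length. These jumps contribute at most $2^{-h}\cA(H')$.

\emph{The integral of $x^<$.} Consider the cell after a cut $z\in E_k$, and put $u=2^{-H'}s(z)$. Rewards are nonincreasing, and each item has total mass at most $1$. So the part of $x^<$ lying in $[z-u,z]$ contributes at most $u$.

Let $\bar x_j$ be the mass of $j$ in earlier cells and to the left of $z-u$. By~\eqref{eq:native}, the remaining contribution is at most $2^{2-h}\ell(z)\sum_j\bar x_jm_j(t_k/2)$. Earlier cells precede epoch $k$, and
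\[
m_j(t_k/2)\le\Pr[X_j\ge t'_{k-1}]+2^{1-g}m_j(t'_{k-1}).
\]
By~\eqref{eq:P} and $2^{-g}=\xi$, we get $\sum_j\bar x_jm_j(t_k/2)\le\act(z,u)+4\xi$. Summing over the cuts with~\eqref{eq:cuts} gives an expectation of at most $2^{2I-H'}+2^{2-h}(\cA(H')+4\xi)$.
\end{proof}

\begin{lem}\label{lem:gain}
In polynomial time we find either a separator or a policy of value $(\alpha+\Omega(\theta))\,r\cdot x$.
\end{lem}

\begin{proof}
First take $I=I_1$ and $H'=H-2$. By Lemma~\ref{lem:scale}(b), $\cE(3I_1)=0$. Suppose that $y$ is at distance at least $u=2^{-3I_1}s(y)$ from the preceding cut. All jumps counted in $\cov(y)+\prt(y)$ contain $[y-u,y]$. By Lemma~\ref{lem:scale}(b), their mass is at most $2^{3-I_1}$, so $y$ is not blocked. Blocked points are counted in $\cA(H')$, so~\eqref{eq:cuts} gives $\mathsf{Bl}\le2^{1-I_1}\cA(H')$. Since $\cA(H')\le3\Theta$, the bound of Lemma~\ref{lem:value} is at least
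\begin{equation}\label{eq:optA}
\alpha+c\cL^*-O(\Theta/\sqrt{I_1}).
\end{equation}

Next take $I=I_2$ and $H'=3I_2$. Floating and blocked points have measure at most $\cL^*$. Also $\cE(3I_2)\le2\cL^*$ by Lemma~\ref{lem:scale}(c), and $\cA(H')\le4$. So $\mathsf{Bl}+\mathsf{Err}=O(\cL^*+\xi)$, and the points that are not native have expected measure $O(\cL^*+\xi)$.

Let a jump $J$ be counted in $\cJ(H+1)$ at a native point $y$. Then it is counted in $\cov(y)$, unless an end of $J$ is within $2\ell(y)\le2^{H+2-I_2}|J|\le\xi|J|$ of $y$. Hence $\E\int_{\rm native}\cov\ge\cJ(H+1)-O(\cL^*+\xi)$. Lemma~\ref{lem:scale}(a,c) gives $\cJ(H+1)\ge\Theta/9-3\cL^*$. So the bound of Lemma~\ref{lem:value} is at least
\begin{equation}\label{eq:optB}
\alpha+\Omega(\Theta)-O(\cL^*+\xi).
\end{equation}

The hidden constants do not depend on $I_1$, and $\xi\le\theta\Theta$. If $\cL^*$ is below a small enough constant times $\Theta$, then~\eqref{eq:optB} is $\alpha+\Omega(\Theta)$. Otherwise~\eqref{eq:optA} is $\alpha+\Omega(\Theta)$, provided that $I_1$ is large enough.

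Sample polynomially many pairs $(i,\omega)$ for each value of $I$. Return a separator if one is found, and otherwise the best policy. The deletions in Step 1 cost only $O(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
Since $\max_jr_j(0)\le\opt\le n\max_jr_j(0)$, we can guess a number $V\in[(1-\xi)\opt,\opt]$. Let $\mathcal P$ be the polytope of vectors $x\ge0$ that satisfy~\eqref{eq:P} and $r\cdot x\ge V$. It contains the marginals $x^*$ of an optimal policy.

Start from any $x\in\mathcal P$ and apply Lemma~\ref{lem:gain}. If it returns a separator, project $x$ onto the valid halfspace and then onto $\mathcal P$, and repeat. Both sets contain $x^*$, so $\|x-x^*\|^2$ decreases by an inverse polynomial each time. After polynomially many iterations we therefore obtain a policy. Its value is at least $(\alpha+\Omega(\theta))(1-\xi)\opt=(\alpha+\Omega(\theta))\opt$, and $\theta$ depends only on $\e$. We cut off each guess after this many iterations, and return the best policy found.
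\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sk} and~\ref{thm:sdr}]
Start with Lemma~\ref{lem:base} and apply Theorem~\ref{thm:boost} at most $\lceil1/\delta\rceil$ times. Each application makes polynomially many calls on instances of polynomial size, and its policy is assembled from the returned ones. The depth of the recursion is constant, which proves Theorem~\ref{thm:sdr}.

For \SK, take $r_j(t)=\E[P_j\mathbf 1(t+X_j\le C)]$. An item is chosen before its outcome is seen, so expected profit equals expected reward. Observed profits say nothing about unused items, and can be replaced by private coins. Removing idle time does not lower the value. So the two problems have the same optimum, and our policy gives an \SK\ policy of at least the same value.
\end{proof}

\section{Concluding Remarks}

Extra capacity is not needed to approximate the adaptive optimum of stochastic knapsack. The proof relies on two features of the problem: playing earlier never lowers a reward, and an item has the same size distribution whenever it is played. Cancelations break the second feature, and our result does not cover them. We also leave open whether there is a deterministic scheme, or one with running time $f(\e)$ times a fixed polynomial.

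\appendix
\section{Missing Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Consider the plays that start before $T$. All but the last have total size below $T$. So $\sum\min(X_j/T,1)\le2$ over these plays, and at most one of them has $X_j\ge T$. The decision to play $j$ before $T$ is independent of $X_j$. Taking expectations gives~\eqref{eq:P}.

The algorithm is that of~\cite{GKMR}. Maximize $r\cdot x$ subject to~\eqref{eq:P}. Independently give each item $j$ the label $t$ with probability $x(j,t)/4$, and play the labeled items in order of their labels. Suppose that $j$ has label $t$. By~\eqref{eq:P} with $T=t^+$ and Markov's inequality, the other items with labels at most $t$ have total size at least $t^+$ with probability at most $1/2$. So the value is at least $r\cdot x/8\ge\opt/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
This is online gradient descent~\cite{Zin}. Let $z^{(k)}=(z_1,\dots,z_d)$ belong to the policy found for $\lambda^{(k)}$. Let $\lambda^{(k+1)}$ be the projection of $\lambda^{(k)}-z^{(k)}/\sqrt N$ onto the box. For any $\lambda$ in the box, telescoping $\|\lambda^{(k)}-\lambda\|^2$ gives
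\[
\frac1N\sum_{k=1}^N(\lambda^{(k)}-\lambda)\cdot z^{(k)}\le\frac{\|U\|^2+\max_k\|z^{(k)}\|^2}{2\sqrt N}.
\]
For a large polynomial $N$, the uniform mixture therefore has $z_0+\lambda\cdot z\ge v$ for all such $\lambda$, up to an inverse polynomial. Minimize over $\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Split $(0,1]$ into the intervals $(\xi^{l+1},\xi^l]$, and delete those with $l$ in one residue class modulo $1/\xi$. We try all residues. For one of them, the plays of $\pi$ with rewards in the deleted intervals earn at most $\xi$.

The remaining maximal intervals $(w',w]$ satisfy $w\le Kw'$. Discard those with $w<\xi/n$, which costs at most $\xi$. For each remaining interval and each item $j$, create a copy of $j$ with an independent size. The copy has weight $w$ and reward $\min(r_j(t),w)\cdot\mathbf 1(r_j(t)>w')$.

The policy $\pi$ plays the copy whose interval contains its current reward, and simulates the item if there is none. Times and lateness are unchanged.

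Conversely, given a policy for the copies, play $j$ when its first copy is requested, and simulate the later copies. Suppose that the first request is at time $t$. Because of the deleted intervals, all copies of $j$ together earn at most $r_j(t)(1+\xi+\xi^2+\cdots)$. So we keep a fraction $1-\xi$ of the value. In particular, the new optimum is at most $2$.

Finally, stop $\pi$ once its total reward exceeds $1/\xi$. This happens with probability at most $2\xi$, and the expected remaining reward is then at most $2$. The total weight played is now at most $K(1/\xi+1)=B$.
\end{proof}

\end{document}
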